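\documentclass[12pt,leqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Fourier--Jacobi coefficients, lattice points on spheres, and optimal bounds for orthogonal cusp forms}
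\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth exponent of the Fourier coefficients of holomorphic cusp forms on $\Or(2,n)$ for all $n\geq 6$. For weight $k$ and any arithmetic group we prove that $a(\lambda)\ll Q(\lambda)^{(k-1)/2+\eps}$, and Gritsenko lifts show that this exponent cannot be lowered. The bound is deduced from the estimate $\|\phi_m\|^2\ll m^{k-1+\eps}$ for the Fourier--Jacobi coefficients, which is the orthogonal analogue of a conjecture of Kohnen and is also optimal. The proof uses a recursion from the index $m$ to indices of size $\sqrt m$, together with a uniform count of lattice points on spheres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the size of the coefficients in the two expansions
\begin{equation}\label{Eq:expansions}
F(Z)=\sum_{\lambda}a(\lambda)e((\lambda,Z))=\sum_{m>0}\phi_m(\tau,z)e(m\omega),\qquad Z=(\omega,z,\tau),
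\end{equation}
of a holomorphic cusp form $F$ of weight $k$ for an arithmetic subgroup of $\Or(V)$. Here $V$ is a rational quadratic space of signature $(2,n)$. We assume that $V$ contains an isotropic plane, which is automatic for $n\geq5$. The index $\lambda$ runs over the points of a lattice in the positive cone of a quadratic form $Q$ of signature $(1,n-1)$, and $\phi_m$ is a Jacobi form, with Petersson norm $\|\phi_m\|$. For $n=3,4,6$ one obtains Siegel, Hermitian and quaternionic modular forms of degree two, and $Q$ is the determinant.

Hecke's argument gives
\begin{equation}\label{Eq:Hecke}
a(\lambda)\ll Q(\lambda)^{k/2},\qquad \|\phi_m\|^2\ll m^k.
\end{equation}
The Ramanujan--Petersson problem for Fourier coefficients asks for the true exponents. It does not reduce to a question about Hecke eigenvalues, because there are many inequivalent $\lambda$ with a given value of $Q$, and the eigenvalues do not separate them. We solve the problem, for both expansions, when $n\geq 6$.

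\subsection{Previous bounds for Fourier coefficients}
Most of the earlier work concerns $n=3$. Resnikoff and Salda\~na \cite{RS} conjectured the exponent $k/2-3/4$ for $a(\lambda)$. Saito--Kurokawa lifts violate this, and the exponent expected for the whole cuspidal space is $(k-1)/2$. For fundamental $\lambda$ it is obtained under the generalized Riemann hypothesis in \cite{JLS}. Unconditionally, Kitaoka \cite{Ki} saved $1/4$ over \eqref{Eq:Hecke} and Kohnen \cite{Ko1} saved $13/36$. A recent preprint \cite{Rec} announces the saving $5/12$.

Kohnen's method has two steps. One first bounds a coefficient of the Jacobi form $\phi_m$ in terms of $\|\phi_m\|$, using Poincar\'e series. One then bounds $\|\phi_m\|$ by applying Landau's theorem to the Dirichlet series of Kohnen and Skoruppa \cite{KS}. The method was extended to higher degree in \cite{BK}. In degree two the second step gives $\|\phi_m\|^2\ll m^{k-4/9+\eps}$, whereas Kohnen \cite{Ko2} conjectured the bound $m^{k-1+\eps}$. See \cite{KP} for evidence. The corresponding Dirichlet series on $\Or(2,n)$ is studied by Psyroukis \cite{Ps}.

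A bound extracted from the error term of a summatory function falls short of the average size $m^{k-1}$ by a positive power of $m$. To our knowledge, neither of the two optimal exponents was known for the whole cuspidal space in any dimension $n\geq 3$.

\subsection{A recursion for the Petersson norms}
We keep Kohnen's division into two steps, but treat both differently.

The norm $\|\phi_m\|^2$ is controlled by the $|a(\lambda)|^2$ with $Q(\lambda)$ up to about $m$. Each class of $\lambda$ is weighted by the number of isotropic lattice vectors $x$ with $(\lambda,x)=m$. Weights of this kind are familiar from \cite{KS,Ps}. The vectors $x$ lie on a sphere in a translate of the lattice $\lambda^\perp$, and we count them uniformly in $\lambda$. For $n\geq 6$ and primitive $\lambda$ the count is no larger than expected. For $\lambda$ divisible by $f$ our bound is larger by a factor $f$, so we need to know that such $\lambda$ carry little mass.

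By reduction theory, every $\lambda$ with $Q(\lambda)\ll m$ occurs in a Fourier--Jacobi coefficient of index $m'\ll\sqrt m$, and $f$ divides $m'$. Thus any bound for the norms limits the mass of the imprimitive vectors, and thereby implies a better bound for the norms. Each round halves the loss in the exponent.

To pass from $\|\phi_m\|$ to a single coefficient, we isolate one theta component of $\phi_m$. It corresponds to a vector in a finite Weil representation which is an eigenvector for a maximal abelian subgroup of the Heisenberg group. Its matrix coefficients are therefore small, and its translates under $\SL_2(\Z)$ are nearly orthogonal. Bessel's inequality then replaces Poincar\'e series, and no condition on the weight or the group is needed.

\subsection{Main results}
Put
\[
\theta_n=\max\Big\{0,\frac{6-n}{4}\Big\}.
\]

\begin{theo}\label{Theo:Fourier}
Let $n\geq 4$, and let $F$ be a cusp form of weight $k$ for an arithmetic subgroup of $\Or(V)$. Then
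\[
a(\lambda)\ll_{F,\eps}Q(\lambda)^{\frac{k-1}{2}+\frac{\theta_n}{4}+\eps}.
\]
In particular, for $n\geq 6$,
\begin{equation}\label{Eq:main1}
a(\lambda)\ll_{F,\eps}Q(\lambda)^{\frac{k-1}{2}+\eps}.
\end{equation}
\end{theo}

\begin{theo}\label{Theo:FJ}
Under the same assumptions, $\|\phi_m\|^2\ll_{F,\eps}m^{k-1+\theta_n+\eps}$. In particular, for $n\geq 6$,
\begin{equation}\label{Eq:main2}
\|\phi_m\|^2\ll_{F,\eps}m^{k-1+\eps}.
\end{equation}
\end{theo}

\begin{theo}\label{Theo:optimal}
Let $n\geq 6$. For every $V$ and every sufficiently large even $k$, there is a cusp form of weight $k$ for which neither $(k-1)/2$ in \eqref{Eq:main1} nor $k-1$ in \eqref{Eq:main2} can be replaced by a smaller number.
\end{theo}

\begin{rem}
The form $F$ need not be a Hecke eigenform. The theorems apply at every cusp, and to forms with a character of finite order.
\end{rem}

\begin{rem}
For $n=4$ and $n=5$, Theorem \ref{Theo:Fourier} saves $3/8$ and $7/16$ over \eqref{Eq:Hecke}. These cases need no additional work, but we do not expect the exponents to be optimal. We prove nothing for $n=3$. The threshold $n=6$ arises because $\lambda^\perp$ then has rank five, the first rank in which our count of lattice points is sharp.
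\end{rem}

\subsection{Organisation of the paper}
Section \ref{Sec:Notation} fixes notation and recalls the theta decomposition. Section \ref{Sec:compare} proves three inequalities between Fourier coefficients and Petersson norms. In Section \ref{Sec:proofs} we state the lattice point estimate and deduce the theorems from it. The estimate itself is proved in Section \ref{Sec:count}.

\section{Notations and preliminary results}\label{Sec:Notation}

\subsection{Basics}
Write $e(x)=e^{2\pi ix}$ and
\[
r=n-2\geq 2,\qquad \kappa=k-r/2.
\]
The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\eps$, on the cusp form and on the lattices fixed below, but never on $m$ or $\lambda$.

Let $U$ be the hyperbolic plane over $\Z$. We may write $V=L\otimes\Q$ with
\[
L=U\oplus L_1,\qquad L_1=U\oplus L_0(-1).
\]
Here $L_0$ is an even positive definite lattice of rank $r$, with quadratic form $Q_0$ and bilinear form $(\cdot,\cdot)_0$. A star denotes the dual lattice. Vectors of $L_1\otimes\R$ are written $\lambda=(t,\mu,m)$, and
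\[
Q(\lambda)=\tfrac12(\lambda,\lambda)=tm-Q_0(\mu).
\]
The isotropic vector $x_0=(1,0,0)$ satisfies $(\lambda,x_0)=m$. Let $\cC$ be the cone $Q>0$, $m>0$. The tube domain consists of the $Z=(\omega,z,\tau)\in L_1\otimes\C$ with $\im Z\in\cC$. We write $\tau=u+iv$.

The subgroup $\Or^+(V)$ preserving this domain acts on functions by the weight $k$ slash operator $F\mapsto F|g$. See \cite[\S1]{CG} for explicit formulas. It contains the translations, the linear action of $\Or^+(L_1\otimes\Q)$, and the group $\SL_2(\Z)\subset\Or^+(L)$ which acts on $\tau$ in the usual way.

Let $\cS_k$ be the space of all cusp forms of weight $k$, for all arithmetic subgroups of $\Or^+(V)$. It is stable under $\Or^+(V)$. For $F\in\cS_k$ the function $|F(Z)|Q(\im Z)^{k/2}$ is bounded.

\begin{defn}
A positive integer $N$ is a \emph{level} of $F\in\cS_k$ if the $N$-th power of every element of $\Or^+(L)$ fixes $F$.
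\end{defn}

Levels exist, and any multiple of a level is a level. The forms $F|g$ with $g\in\Or^+(L)$ have the same levels as $F$. Fix a level $N$ and put
\[
\Lambda=N^{-1}L_1^*.
\]
In \eqref{Eq:expansions} we then have $\lambda\in\Lambda\cap\cC$ and $m\in N^{-1}\Z$. In particular $Q(\lambda)\gg1$ and $m\gg1$.

Let $\Gamma_1$ be the stabilizer of $F$ in $\Or^+(L_1)$. It has finite index, and $a(\gamma\lambda)=a(\lambda)$ for $\gamma\in\Gamma_1$. It contains the group $E$ of Eichler transformations
\[
(t,\mu,m)\mapsto(t+(\mu,x)_0+mQ_0(x),\,\mu+mx,\,m),\qquad x\in NL_0.
\]
The group $E$ has finite index in the stabilizer of $x_0$ in $\Or^+(L_1)$. We put
\[
\Lambda_m=E\backslash\{\lambda\in\Lambda\cap\cC:(\lambda,x_0)=m\}.
\]

\begin{lem}\label{Lem:reduction}
There are finitely many isotropic vectors $x_j\in L_1$, of the form $x_j=g_jx_0$ with $g_j\in\Or^+(L_1\otimes\Q)$, such that every $\Gamma_1$-orbit in $\cC$ contains a vector $\lambda$ with $0<(\lambda,x_j)\ll Q(\lambda)^{1/2}$ for some $j$.
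\end{lem}
\begin{proof}
The group $\Gamma_1$ is a non-cocompact arithmetic lattice acting on the hyperbolic space $\{\lambda\in\cC:Q(\lambda)=1\}$. By reduction theory \cite{Bo}, the quotient is covered by a compact set and finitely many horoballs $(\lambda,x_j)\leq1$, with $x_j\in L_1$ isotropic and in the closure of $\cC$. On the compact set any $(\lambda,x_j)$ is bounded. Witt's theorem provides the $g_j$.
\end{proof}

The form $F_j(Z)=F(g_jZ)$ lies in $\cS_k$. Its coefficient at $g_j^{-1}\lambda$ is $a(\lambda)$, and this coefficient belongs to the Fourier--Jacobi coefficient of $F_j$ of index $(\lambda,x_j)$.

\subsection{Theta decomposition and the Weil representation}
The group
\[
\cD_m=N^{-1}L_0^*/mNL_0
\]
is, after scaling by $m$, the discriminant group of the even lattice $(NL_0,mQ_0)$. It carries the nondegenerate pairing $(\mu,\nu)_0/m \bmod 1$. The invariance of $a$ under $E$ gives $\phi_m=\sum_{\mu\in\cD_m}h_\mu\vartheta_\mu$, where
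\[
h_\mu(\tau)=\sum_{t}a(t,\mu,m)\,e\Big(\frac{Q(t,\mu,m)}{m}\tau\Big),\qquad
\vartheta_\mu(\tau,z)=\sum_{\nu\in\mu+mNL_0}e\Big(\frac{Q_0(\nu)}{m}\tau-(\nu,z)_0\Big).
\]
Let $h^F=\sum_\mu h_\mu\ee_\mu\in\C[\cD_m]$, where the $\ee_\mu$ form the standard orthonormal basis. The theta transformation formula (see \cite[\S5]{EZ} and \cite[\S1]{CG}) gives
\begin{equation}\label{Eq:transform}
h^F(\gamma\tau)=(c\tau+d)^\kappa\rho(\gamma)\,h^{F|\gamma}(\tau),\qquad \gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(\Z).
\end{equation}
Here $\rho$ is the dual Weil representation of $\cD_m$. It is unitary, and multiplicative up to sign.

The $h_\mu$ are cusp forms of weight $\kappa$ for subgroups of finite index. So $\cS_k=0$ unless $\kappa>0$, and we assume $\kappa>0$ from now on.

\begin{lem}\label{Lem:Weil}
Let $m_1=mN^2\in\Z$. If $\gamma\in\SL_2(\Z)$ has lower left entry $c$, then
\[
|\langle\rho(\gamma)\ee_\mu,\ee_\mu\rangle|\leq\Big(\frac{\gcd(c,m_1)}{m_1}\Big)^{r/2}.
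\]
\end{lem}
\begin{proof}
For $x,y\in\cD_m$ let $W(x,y)\ee_\nu=e((y,\nu)_0/m)\,\ee_{\nu+x}$. Conjugation by $\rho$ permutes these operators up to scalars, through the standard action of $\SL_2(\Z)$ on $\cD_m^2$. One checks this on the two generators, which act by a quadratic phase and by a finite Fourier transform. In particular $\rho(\gamma)W(0,y)\rho(\gamma)^{-1}$ is a multiple of $W(\pm cy,y')$ for some $y'$.

Since $\ee_\mu$ is an eigenvector of every $W(0,y)$, the coordinates of the unit vector $\rho(\gamma)\ee_\mu$ have constant absolute value along each coset of $c\cD_m$. They are therefore at most $|c\cD_m|^{-1/2}$. Finally, $\cD_m$ contains $N^{-1}L_0/mNL_0\simeq(\Z/m_1\Z)^r$.
\end{proof}

\subsection{Normalization of norms}
Let $\|\phi_m\|^2$ be the average of
\[
|\phi_m(\tau,z)|^2v^ke^{-4\pi mQ_0(\im z)/v}
\]
with respect to the invariant measure, over a fundamental domain for the stabilizer of $F$ in the integral Jacobi group.

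Let $\cF$ be the standard fundamental domain for $\SL_2(\Z)$, and let $d^*\tau=v^{-2}du\,dv$. Define
\[
P(m)=P_F(m)=\sum_G\int_{\cF}|h^G(\tau)|^2v^\kappa\,d^*\tau,
\]
where $G$ runs over the finite set $\{F|\gamma:\gamma\in\SL_2(\Z)\}$. The $\vartheta_\mu$ are orthogonal, and integrating over $z$ as in \cite[Theorem 5.3]{EZ} gives
\begin{equation}\label{Eq:normP}
\|\phi_m\|^2=c_F\,m^{-r/2}P(m),
\end{equation}
with $c_F>0$ independent of $m$. Changing the level multiplies $P$ by a constant.

\begin{lem}\label{Lem:average}
For $X\geq1$ we have $\sum_{m\leq X}\|\phi_m\|^2\ll X^k$.
\end{lem}
\begin{proof}
Take $\im\omega=Q_0(\im z)/v+1/X$, so that $Q(\im Z)=v/X$. Parseval's identity in the real part of $\omega$ gives
\[
\sum_m|\phi_m(\tau,z)|^2v^ke^{-4\pi mQ_0(\im z)/v}e^{-4\pi m/X}\ll X^k.
\]
Now average over $(\tau,z)$.
\end{proof}

\section{Fourier coefficients and Petersson norms}\label{Sec:compare}

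The frequencies of each $h_\mu$ lie in one coset of $N^{-1}\Z$. Hence
\begin{equation}\label{Eq:Parseval}
\frac1N\int_0^N|h_\mu(u+iv)|^2du=\sum_t|a(t,\mu,m)|^2e^{-4\pi vQ(t,\mu,m)/m}.
\end{equation}
If we also sum over $\mu\in\cD_m$, the right side becomes a sum over $\Lambda_m$. We use \eqref{Eq:Parseval} both high and low in the upper half-plane.

\subsection{Bounding the norm by coefficients}

\begin{lem}\label{Lem:upper}
Let $a_G$ denote the Fourier coefficients of $G$. Then
\[
P(m)\ll\sum_G\sum_{\lambda\in\Lambda_m}|a_G(\lambda)|^2\Big(\frac{m}{Q(\lambda)}\Big)^\kappa e^{-Q(\lambda)/m}.
\]
\end{lem}
\begin{proof}
Enlarge $\cF$ to the region $|u|\leq N/2$, $v\geq\sqrt3/2$, and apply \eqref{Eq:Parseval}. It remains to note that for $A>0$,
\[
\int_{\sqrt3/2}^\infty e^{-4\pi Av}v^{\kappa-2}dv\ll e^{-A}\int_0^\infty e^{-2\pi Av}v^{\kappa-1}dv\ll e^{-A}A^{-\kappa}.\qedhere
\]
\end{proof}

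\subsection{Bounding coefficients by the norm}
For $v_0>0$, let $\cB$ be the box $0\leq u\leq N$, $v_0\leq v\leq2v_0$.

\begin{lem}\label{Lem:box}
Let $w\in\cB$. If $\delta\in\SL_2(\Z)$ and $\delta w\in\cB$, then the lower left entry of $\delta$ satisfies $|c|\leq\sqrt2/v_0$. For each value of $c$ there are $O(1)$ such $\delta$.
\end{lem}
\begin{proof}
The bottom row $(c,d)$ satisfies $|cw+d|^2=\im w/\im\delta w\leq2$. This bounds $c$, and leaves $O(1)$ values of $d$ for each $c$. The bottom row determines $\delta$ up to a translation, for which there are at most $N+1$ choices.
\end{proof}

\begin{lem}\label{Lem:dyadic}
For $D>0$,
\[
\sum_{\lambda\in\Lambda_m,\ D\leq Q(\lambda)<2D}|a(\lambda)|^2\ll\Big(\frac Dm\Big)^\kappa\Big(1+\frac mD\Big)P(m).
\]
\end{lem}
\begin{proof}
Take $v_0=m/D$. By \eqref{Eq:Parseval}, the left side is
\[
\ll v_0^{1-\kappa}\int_\cB|h^F(\tau)|^2v^\kappa\,d^*\tau.
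\]
Cover $\cB$ by translates of $\cF$ and use \eqref{Eq:transform}. By Lemma \ref{Lem:box}, each $\tau\in\cF$ has $O(1+1/v_0)$ translates in $\cB$. So the integral is $\ll(1+1/v_0)P(m)$.
\end{proof}

For a single coefficient we can do better by a factor of about $m$.

\begin{prop}\label{Prop:single}
For $\lambda=(t,\mu,m)\in\Lambda\cap\cC$,
\[
|a(\lambda)|^2\ll\Big(\frac{Q(\lambda)}m\Big)^\kappa\Big(\frac m{Q(\lambda)}+m^{\eps-1}\Big)P(m).
\]
\end{prop}
\begin{proof}
Take $v_0=m/Q(\lambda)$. By \eqref{Eq:Parseval} and \eqref{Eq:transform},
\begin{align*}
v_0^{\kappa-1}|a(\lambda)|^2&\ll\int_\cB|h_\mu(\tau)|^2v^\kappa\,d^*\tau\\
&\leq\sum_G\int_\cF\ \sum_{\gamma:\,\gamma\tau\in\cB}|\langle h^G(\tau),\rho(\gamma)^{-1}\ee_\mu\rangle|^2\,v^\kappa\,d^*\tau.
\end{align*}
To the inner sum we apply Bombieri's form of Bessel's inequality,
\[
\sum_i|\langle h,\xi_i\rangle|^2\leq|h|^2\max_i\sum_j|\langle\xi_i,\xi_j\rangle|.
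\]
The inner product attached to $\gamma$ and $\gamma'$ has absolute value $|\langle\rho(\delta)\ee_\mu,\ee_\mu\rangle|$, where $\delta=\gamma'\gamma^{-1}$ maps the point $\gamma\tau\in\cB$ into $\cB$. By Lemmas \ref{Lem:Weil} and \ref{Lem:box}, the maximum is
\[
\ll1+\sum_{1\leq c\leq\sqrt2/v_0}\Big(\frac{\gcd(c,m_1)}{m_1}\Big)^{r/2}
\ll1+\sum_{g\mid m_1}\frac1{gv_0}\Big(\frac g{m_1}\Big)^{r/2}
\ll1+\frac{m^\eps}{mv_0}.
\]
The last step uses $r\geq2$. We conclude that $|a(\lambda)|^2\ll v_0^{-\kappa}(v_0+m^{\eps-1})P(m)$.
\end{proof}

\section{Proofs of the main theorems}\label{Sec:proofs}

For $\lambda\in\Lambda\cap\cC$ and positive $m\in N^{-1}\Z$, let
\[
R(\lambda,m)=\#\{x\in L_1:Q(x)=0,\ (\lambda,x)=m\}.
\]
The arithmetic input is the following estimate. We take it for granted in this section and prove it in Section \ref{Sec:count}. Put
\[
\sigma=\max\{r-2,r/2\}=r-2+2\theta_n.
\]

\begin{lem}\label{Lem:count}
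Let $f$ be the largest integer with $\lambda\in f\Lambda$, and let $Y=m/Q(\lambda)^{1/2}$. Then $R(\lambda,m)=0$ unless $f\mid Nm$, and
\[
R(\lambda,m)\ll(mQ(\lambda))^\eps\Big(\frac{fY^{r-1}}{Q(\lambda)^{1/2}}+Y^\sigma+1\Big).
\]
\end{lem}

\subsection{The mass of imprimitive vectors}

\begin{defn}
For $\theta\geq0$, let $H(\theta)$ be the statement that
\[
P_F(m)\ll_Fm^{\kappa+r-1+\theta}\quad\text{for every }F\in\cS_k.
\]
By \eqref{Eq:normP}, this is equivalent to $\|\phi_m\|^2\ll_F m^{k-1+\theta}$ for every $F\in\cS_k$.
\end{defn}

We quantify over all arithmetic groups because the recursion passes from $F$ to the forms $F_j$ of Section \ref{Sec:Notation}. For an integer $f\geq1$ and for $D\gg1$, put
\[
S(D,f)=\sum_{\substack{\lambda\in\Gamma_1\backslash(f\Lambda\cap\cC)\\D\leq Q(\lambda)<2D}}|a(\lambda)|^2.
\]

\begin{lem}\label{Lem:mass}
\begin{enumerate}
\item We have $S(D,1)\ll D^k$.
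\item If $H(\theta)$ holds, then $S(D,f)\ll f^{-1}D^{k+\theta/2}$, uniformly in $f$.
\end{enumerate}
\end{lem}
\begin{proof}
In each class choose a representative $\lambda$ and an index $j$ as in Lemma \ref{Lem:reduction}, and put $m'=(\lambda,x_j)$. Then $0<m'\ll\sqrt D$. Moreover $m'\in(f/N)\Z$, because $\lambda\in f\Lambda$ and $x_j\in L_1$.

Choose a level of $F_j$ which is so divisible that the associated group $E_j$ of Eichler transformations satisfies $g_jE_jg_j^{-1}\subset\Gamma_1$. Distinct classes with the same $j$ then give vectors $g_j^{-1}\lambda$ which are distinct modulo $E_j$. Since $m'/D\ll1$, Lemma \ref{Lem:dyadic} applied to $F_j$ yields
\begin{equation}\label{Eq:massbound}
S(D,f)\ll D^\kappa\sum_j\sum_{\substack{0<m'\ll\sqrt D\\m'\in(f/N)\Z}}m'^{-\kappa}P_{F_j}(m').
\end{equation}

By \eqref{Eq:normP} and Lemma \ref{Lem:average}, the terms with $m'\asymp X$ contribute $O(X^{-\kappa+r/2+k})=O(X^r)$ to the inner sum. Summing dyadically gives $S(D,1)\ll D^{\kappa+r/2}=D^k$. This is (1).

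Under $H(\theta)$, each term of the inner sum is $\ll m'^{\,r-1+\theta}\ll D^{(r-1+\theta)/2}$. There are $O(\sqrt D/f)$ terms, and (2) follows.
\end{proof}

\subsection{The proof of Theorem \ref{Theo:FJ}}

\begin{prop}\label{Prop:recursion}
If $H(\theta)$ holds, then so does $H(\max\{\theta/2,\theta_n\}+\eps)$ for every $\eps>0$.
\end{prop}
\begin{proof}
We start from Lemma \ref{Lem:upper}. The forms $G$ are finite in number and lie in $\cS_k$, so it suffices to treat the term $G=F$.

The elements of $\Lambda_m$ in a given orbit $\Gamma_1\lambda$ are the $\gamma\lambda$ with $\gamma\in E\backslash\Gamma_1$ and $(\lambda,\gamma^{-1}x_0)=m$. The map $\gamma\mapsto\gamma^{-1}x_0$ on $E\backslash\Gamma_1$ has fibres of bounded size. Thus the orbit contains $O(R(\lambda,m))$ elements of $\Lambda_m$, and we have to bound
\[
\sum_{\lambda\in\Gamma_1\backslash(\Lambda\cap\cC)}|a(\lambda)|^2R(\lambda,m)\Big(\frac m{Q(\lambda)}\Big)^\kappa e^{-Q(\lambda)/m}.
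\]
Split this sum into dyadic ranges $D\leq Q(\lambda)<2D$ with $D\gg1$. By Lemma \ref{Lem:count}, one range contributes at most a constant times
\[
(mD)^\eps e^{-D/m}\Big(\frac mD\Big)^\kappa\bigg(\frac{m^{r-1}}{D^{r/2}}\sum_{f\mid Nm}fS(D,f)+\Big(\frac{m^\sigma}{D^{\sigma/2}}+1\Big)S(D,1)\bigg).
\]
Now apply Lemma \ref{Lem:mass}, whose second part cancels the factor $f$. As $k=\kappa+r/2$, we get
\[
\ll(mD)^\eps e^{-D/m}m^\kappa\Big(m^{r-1}D^{\theta/2}+m^\sigma D^{(r-\sigma)/2}+D^{r/2}\Big).
\]
The exponents of $D$ are nonnegative. Summing over dyadic $D$ therefore gives
\[
P(m)\ll m^{\kappa+\eps}\Big(m^{r-1+\theta/2}+m^{(r+\sigma)/2}+m^{r/2}\Big).
\]
Since $(r+\sigma)/2=r-1+\theta_n$ and $r/2\leq r-1$, this proves the proposition.
\end{proof}

Lemma \ref{Lem:average} gives $H(1)$. For any fixed $\eps>0$, finitely many applications of Proposition \ref{Prop:recursion} lead from $H(1)$ to $H(\theta_n+\eps)$. This proves Theorem \ref{Theo:FJ}.

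\subsection{The proof of Theorem \ref{Theo:Fourier}}
By Lemma \ref{Lem:reduction}, after replacing $F$ by one of the finitely many forms $F_j$, we may assume that $\lambda=(t,\mu,m)$ with $m\ll Q(\lambda)^{1/2}$. Then $m/Q(\lambda)\ll1/m$. Proposition \ref{Prop:single} and $H(\theta_n+\eps)$ give
\[
|a(\lambda)|^2\ll Q(\lambda)^\kappa m^{r-2+\theta_n+\eps}\ll Q(\lambda)^{\kappa+r/2-1+\theta_n/2+\eps}.
\]
The second step uses $r\geq2$. Since $\kappa+r/2=k$, this is Theorem \ref{Theo:Fourier}.

\subsection{The proof of Theorem \ref{Theo:optimal}}
Choose $L_0$ to be a maximal even lattice in its rational quadratic space. For large even $k$ there is a nonzero Jacobi cusp form of weight $k$ and index $L_0$, for instance $\Delta$ times a Jacobi Eisenstein series. Let $c(t,\mu)$ be its Fourier coefficients.

The lifting theorem of Gritsenko \cite{Gr} (see also \cite{Su,Kr}) states that the numbers
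\[
a(t,\mu,m)=\sum_{f\geq1,\ f^{-1}(t,\mu,m)\in L_1^*}f^{k-1}c\Big(\frac{tm}{f^2},\frac\mu f\Big),\qquad(t,\mu,m)\in L_1^*\cap\cC,
\]
are the Fourier coefficients of a modular form $F$ of weight $k$ for the discriminant kernel in $\Or^+(L)$. Because $L$ is maximal, $F$ is a cusp form.

Fix $\lambda_1=(t,\mu,1)$ with $c(t,\mu)\neq0$. For a prime $p$,
\[
a(p\lambda_1)=p^{k-1}c(t,\mu)+c(p^2t,p\mu).
\]
Hecke's bound for the theta components, which have weight $\kappa$, gives $c(p^2t,p\mu)\ll p^\kappa$. We have $\kappa<k-1$, since $r>2$. So for all large $p$,
\[
|a(p\lambda_1)|\asymp p^{k-1}\asymp Q(p\lambda_1)^{(k-1)/2}.
\]
This shows that the exponent in \eqref{Eq:main1} is optimal.

Proposition \ref{Prop:single} applied to $p\lambda_1$ gives $p^{2k-2}\ll p^{\kappa-1+\eps}P(p)$. By \eqref{Eq:normP} it follows that $\|\phi_p\|^2\gg p^{k-1-\eps}$. So the exponent in \eqref{Eq:main2} is optimal as well.

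\section{Proof of Lemma \ref{Lem:count}}\label{Sec:count}

Bounds for representation numbers that are uniform in the quadratic form appear in \cite{BD,Wa}. We need a version for shifted lattices, with the correct dependence on the determinant and no assumption on the shape of the lattice. It follows from Kloosterman's refinement of the circle method, because our lattices are integral and have nearly cyclic discriminant groups.

\subsection{Setting up}
Write $\lambda=f\lambda_0/N$ with $\lambda_0$ primitive in $L_1^*$. The condition $(\lambda,x)=m$ becomes $(\lambda_0,x)=m_0$, where $m_0=Nm/f$. There are no solutions unless $m_0$ is an integer, which is the first assertion. Assume that it is, and fix $x_1\in L_1$ with $(\lambda_0,x_1)=m_0$.

The space $\lambda_0^\perp$ has dimension $s=r+1\geq3$. It is Euclidean for the inner product $\langle\cdot,\cdot\rangle=-(\cdot,\cdot)$, and $M=L_1\cap\lambda_0^\perp$ is an even lattice in it. Since $(\lambda_0,\cdot)$ maps $L_1$ onto $\Z$ with kernel $M$, the covolume $\mathfrak d$ of $M$ satisfies
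\begin{equation}\label{Eq:covolume}
\mathfrak d^2=\det M=|\det L_1|\,(\lambda_0,\lambda_0),\qquad\mathfrak d\asymp Q(\lambda)^{1/2}/f.
\end{equation}

Let $\xi_0\in M^*$ be the orthogonal projection of $x_1$, and let
\[
X=m_0/(\lambda_0,\lambda_0)^{1/2}=Y/\sqrt2.
\]
Then $R(\lambda,m)$ is the number of zeros $y\in M$ of
\begin{equation}\label{Eq:Phi}
\Phi(y)=-Q(x_1+y)=\tfrac12\big(|\xi_0+y|^2-X^2\big).
\end{equation}
This is a polynomial on $M$ with integer coefficients.

Distinct points of $M$ are at distance at least $\sqrt2$. So $R(\lambda,m)\ll1$ if $X\leq2$, and we assume $X>2$. Put
\[
B=2m_0\det M\,|\det L_1|,
\]
and note that $B,X\ll mQ(\lambda)$. By \eqref{Eq:covolume}, it suffices to prove that
\begin{equation}\label{Eq:goal}
R(\lambda,m)\ll(BX)^\eps\big(\mathfrak d^{-1}X^{s-2}+X^\sigma\big).
\end{equation}

\subsection{The dual lattice and the exponential sums}

\begin{lem}\label{Lem:dual}
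For $\varrho>0$,
\[
\sum_{\eta\in M^*}e^{-\pi|\eta|^2/\varrho^2}\ll1+\mathfrak d(\varrho+\varrho^s).
\]
\end{lem}
\begin{proof}
Let $\ell_1\leq\dots\leq\ell_s$ be the successive minima of $M^*$. The minima of $M$ are $\gg1$, so $\ell_s\ll1$ by transference. Minkowski's second theorem gives $\ell_1\cdots\ell_s\asymp\mathfrak d^{-1}$. Hence $\ell_1\cdots\ell_i\gg\mathfrak d^{-1}$ for every $i$. The number of $\eta\in M^*$ with $|\eta|\leq\varrho$ is therefore
\[
\ll\prod_{i=1}^s(1+\varrho/\ell_i)\ll1+\mathfrak d(\varrho+\varrho^s).
\]
Apply this with radii $2^j\varrho$ for $j\geq0$, and sum.
\end{proof}

For $q\geq1$ and $\eta\in M^*$, define
\[
K(q,\eta)=\sum_{a\in(\Z/q\Z)^\times}\ \sum_{y\in M/qM}e\Big(\frac{a\Phi(y)+\langle\eta,y\rangle}q\Big).
\]
Let $q_B$ be the largest divisor of $q$ composed of primes dividing $B$.

\begin{lem}\label{Lem:Kloosterman}
Uniformly in $\eta$, we have $K(q,\eta)\ll q^{(s+1)/2+\eps}q_B$. Moreover
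\[
\sum_{q\leq Z}q_B\ll Z(BZ)^\eps\qquad(Z\geq1).
\]
\end{lem}
\begin{proof}
By the Chinese remainder theorem, $K(q,\eta)$ is a product of sums of the same kind to the moduli $q_B$ and $q/q_B$, with $\eta$ multiplied by integers.

For the modulus $q_B$ we sum trivially over $a$. Squaring and differencing shows that the square of the absolute value of the sum over $y$ is at most $q_B^s$ times the order of the $q_B$-torsion of $M^*/M$. Orthogonal projection maps $L_1^*$ onto $M^*$, and $L_1/M\simeq\Z$. So $M^*/M$ has a cyclic subgroup of index at most $|L_1^*/L_1|$, and its $q_B$-torsion has order $O(q_B)$. The first factor is thus $\ll q_B^{1+(s+1)/2}$.

Next let $q$ be a power of a prime $p\nmid B$. Then $M\otimes\Z_p$ is unimodular and contains $\xi_0$, and $X^2$ is a $p$-adic unit by \eqref{Eq:covolume}. We shift $y$ by $\xi_0$ in \eqref{Eq:Phi} and evaluate the Gauss sum. Interpreting $p$-integral rationals modulo $q$, we find
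\[
|K(q,\eta)|=q^{s/2}\bigg|\sum_{a\in(\Z/q\Z)^\times}\Big(\frac aq\Big)^se\Big(\frac{-\bar2\,(aX^2+\bar a|\eta|^2)}q\Big)\bigg|.
\]
This is a Kloosterman or Sali\'e sum in which one argument is a unit. It is at most $2q^{1/2}$ by the bounds of Weil and Sali\'e. Multiplying these estimates gives the first claim.

For the second claim, each value of $q_B$ contributes at most $q_B\cdot Z/q_B=Z$. There are $O((BZ)^\eps)$ integers up to $Z$ composed of primes dividing $B$.
\end{proof}

\subsection{Applying the circle method}
We use the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI} and Heath-Brown \cite{HB}, in the form given by Marmon and Vishe \cite[Proposition 1.2]{MV}. For $X\geq1$ and $\eps>0$ there are functions $p_q(\beta)\ll1$ such that, uniformly for $l\in\Z$ and for every $A>0$,
\begin{equation}\label{Eq:delta}
1_{l=0}=\sum_{q\leq X}\ \sum_{a\in(\Z/q\Z)^\times}\int_{|\beta|<(qX)^{-1+\eps}}p_q(\beta)\,e\big((a/q+\beta)l\big)\,d\beta+O_{A,\eps}(X^{-A}).
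\end{equation}

Let $w(\xi)=e^{-\pi|\xi|^2/X^2}$. Then
\[
R(\lambda,m)=e^\pi\sum_{y\in M}w(\xi_0+y)\,1_{\Phi(y)=0}.
\]
We insert \eqref{Eq:delta}. Since $\sum_yw(\xi_0+y)\ll X^s$, its error term contributes $O(1)$.

Up to a constant of absolute value one, $w(\xi_0+y)e(\beta\Phi(y))$ is the Gaussian $e^{-\pi\alpha|\xi|^2}$ evaluated at $\xi=\xi_0+y$, where $\alpha=X^{-2}-i\beta$. Put
\[
T=X^2|\alpha|\asymp1+X^2|\beta|.
\]
The Fourier transform of this Gaussian at $\eta/q$ has absolute value
\[
X^sT^{-s/2}e^{-\pi|\eta|^2/\varrho^2},\qquad\varrho=qT/X.
\]
Now split $y$ into classes modulo $qM$ and apply Poisson summation. The sum over $a$ and over the classes produces $K(q,\eta)$, so
\[
R(\lambda,m)\ll1+\frac{X^s}{\mathfrak d}\sum_{q\leq X}q^{-s}\int_{|\beta|<(qX)^{-1+\eps}}T^{-s/2}\sum_{\eta\in M^*}|K(q,\eta)|\,e^{-\pi|\eta|^2/\varrho^2}\,d\beta.
\]
In the range of integration $\varrho\ll X^\eps$. By Lemma \ref{Lem:dual} the Gaussian sum over $\eta$ is $\ll1+\mathfrak dX^\eps qT/X$. Using Lemma \ref{Lem:Kloosterman} and substituting $b=X^2|\beta|$, we obtain $R(\lambda,m)\ll1+X^\eps(R_1+R_2)$, where
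\begin{align*}
R_1&=\frac{X^{s-2}}{\mathfrak d}\sum_{q\leq X}q^{(1-s)/2}q_B\int_0^\infty(1+b)^{-s/2}\,db,\\
R_2&=X^{s-3}\sum_{q\leq X}q^{(3-s)/2}q_B\int_0^{X^{1+\eps}/q}(1+b)^{1-s/2}\,db.
\end{align*}

The sums over $q$ are estimated by partial summation from the second part of Lemma \ref{Lem:Kloosterman}. As $s\geq3$, we get $R_1\ll(BX)^\eps X^{s-2}/\mathfrak d$. For $R_2$ there are three cases.
\begin{enumerate}
\item If $s\geq5$, the integral is bounded and $q^{(3-s)/2}\leq q^{-1}$. So $R_2\ll(BX)^\eps X^{s-3}$.
\item If $s=4$, the integral is $O(X^\eps)$ and $q^{(3-s)/2}=q^{-1/2}$. So $R_2\ll(BX)^\eps X^{3/2}$.
\item If $s=3$, the integral is $O(X^\eps(X/q)^{1/2})$. So $R_2\ll(BX)^\eps X$.
\end{enumerate}
Since $s=r+1$, in each case $R_2\ll(BX)^\eps X^\sigma$. This proves \eqref{Eq:goal}, and with it Lemma \ref{Lem:count}. \qed

\end{document}
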